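\documentclass[12pt, reqno]{amsart}
\usepackage[body={6.3in,9.3in}]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\KP{\mathsf{P}}
\def\KN{\mathsf{N}}
\def\tD{\widetilde{D}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title[Products of tropical matrices]{Products of tropical matrices: normal forms, cones and growth rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every product of nonnegative $d\times d$ min-plus matrices agrees, entry by entry and up to a relative error $\eps$, with a product of the same matrices that is written with a bounded number of multiplications and powers. The bound depends only on $d$ and $\eps$. We deduce that, on a logarithmic scale, a finitely generated semigroup of such matrices stays within bounded distance of a finite union of rational polyhedral cones. We also deduce that the worst-case cost of a distance automaton on words of length at most $n$ is asymptotic to $c\,n^{\alpha}$, where $\alpha$ is a computable rational number. Every rational $\alpha\in[0,1]$ occurs. This classifies the growth rates whose study was begun by Simon.
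\end{abstract}

\maketitle

\section{Introduction}
We work in the \emph{min-plus} semiring $([0,\infty],\min,+)$, so matrices multiply by the rule $(XY)_{pq}=\min_r(X_{pr}+Y_{rq})$. A \emph{representation} $M$ of an alphabet $\Sigma$ assigns a $d\times d$ matrix $M(a)$ to each letter, and the product $M(w)=M(a_1)\cdots M(a_N)$ to each word $w=a_1\cdots a_N$.

For one letter these products are well understood. The powers of a matrix are governed by its tropical eigenvalues, critical cycles and Kleene stars \cite{But}, which depend on the matrix in a piecewise linear way. Sturmfels and Tran \cite{ST} and Tran \cite{Tran} studied the cones of linearity. One motivation given in \cite{Tran} for classifications of this kind is to learn about \emph{semigroups} of tropical matrices, the subject initiated by Simon \cite{Sim78,Sim88}. For several letters an effective exact description is impossible, since Krob \cite{Krob} showed that one cannot decide whether two given entries of $M(w)$ agree for all $w$. We show that a finite description exists as soon as an arbitrarily small relative error is allowed.

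The \emph{complexity} of a word is the least number of letters that must be written down to express it by concatenations and powers. Exponents are free, so $(a^kb)^l c$ has complexity at most $3$ for all $k,l\geq1$. Our main result is a normal form.

\begin{thm}\label{thm:normal}
For every $d\geq1$ and $0<\eps<1$ there is a computable number $B(d,\eps)$ with the following property. For every representation $M$ of dimension $d$ and every word $w$, there is a word $u$ in the letters of $w$, of complexity at most $B(d,\eps)$, such that
$$(1-\eps)\,|w|\leq |u|\leq |w| \quad\mbox{ and }\quad (1-\eps)\,M(w)_{pq}\leq M(u)_{pq}\leq M(w)_{pq} \quad\mbox{ for all } p,q.$$
\end{thm}

The bound is independent of the number of generators and of their entries. Each entry is approximated relative to its own size, however small it is compared with $|w|$ or with the other entries.

The first consequence is that the semigroup is polyhedral on a logarithmic scale. The \emph{pattern} of a matrix records which entries are $0$, which are $\infty$, and which are neither.

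\begin{thm}\label{thm:cones}
Let $\Sigma$ be finite. Fix a pattern, and let $S$ be its set of positive finite entries. As $w$ ranges over the words for which $M(w)$ has this pattern, the points
$$\big(\log|w|,\ (\log M(w)_{pq})_{(p,q)\in S}\big)$$
form a set at finite Hausdorff distance from a finite union of rational polyhedral cones. These cones can be computed from the patterns of the generators.
\end{thm}

The second consequence concerns growth. A \emph{distance function} is a function of the form $f(w)=\min_{p\in I,q\in F}M(w)_{pq}$, where $\Sigma$ is finite and $I,F$ are sets of indices. These are the functions computed by distance automata. Put
$$G_f(n)=\max\{f(w): |w|\leq n,\ f(w)<\infty\}.$$
Simon \cite{Sim90} discovered that $G_f(n)$ can have order $n^{1/k}$ for each integer $k\geq1$; see also \cite{GLW}. To our knowledge it has been open since then which rates occur, whether there is always an exponent, and whether it can be computed.

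\begin{thm}\label{thm:growth}
Let $f$ be a distance function that takes a positive finite value. There are a rational number $\alpha\in[0,1]$ and a real number $c>0$ such that
$$G_f(n)=(c+o(1))\,n^{\alpha}.$$
If the finite entries of the generators are rational, then $\alpha$ can be computed and $c$ can be approximated to any precision. Every rational $\alpha\in[0,1]$ occurs, with entries in $\{0,1,\infty\}$.
\end{thm}

Any finite family of real max-plus matrices can be brought into our setting, using the eigenvalue and a point of the polytrope of their tropical sum; see Corollary \ref{cor:maxplus}. The bound $B(d,\eps)$ given by our proof is enormous, and we claim no efficient algorithm.

\subsection*{Connections to literature}
Hashiguchi \cite{Has82} proved that boundedness of $G_f$ is decidable. He and Simon showed that unboundedness is witnessed by words built from nested powers \cite{Has90,Sim94}. Those results do not give the order of growth. Theorem \ref{thm:normal} says that nested powers are nearly optimal, for all entries at once.

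The closest work is that of Colcombet and Daviaud \cite{CD}. They compare two distance functions up to a factor $1-\eps$, by approximating sets of products whose entries are normalized by a single additive weight. Entries of smaller order than that weight are not seen by the approximation. We borrow from them the device of using the cost of a chosen path as a weight. Colcombet, Daviaud and Zuleger \cite{CDZ} proved the existence of a computable rational exponent in the dual model, where the value of a word is the \emph{largest} cost of a path. The joint spectral radius of tropical matrices is a constant of the same kind as $c$, with $\alpha=1$, and it cannot be computed exactly \cite{DGM}. Theorem \ref{thm:cones} is analogous to the theorem of Bieri and Groves \cite{BG} on logarithmic limit sets of varieties. For identities satisfied by tropical matrices, a different side of the subject, see \cite{IM,JY}.

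\subsection*{Organization}
Section \ref{sec:re} states a stronger form of Theorem \ref{thm:normal} that is suited to induction, and proves the base case. Section \ref{sec:narrow} contains the main idea. Unless a word has a factor whose matrix is nearly constant, its cheap paths break into boundedly many parts, each of which either misses a state at every position or can be neglected. Section \ref{sec:proof} carries out the induction. Section \ref{sec:cones} derives the cones and the growth rates. The examples in Section \ref{sec:ex} realize all rational exponents.

\subsection*{Notation}
Words are nonempty unless stated otherwise, and the empty word is represented by the identity matrix. A \emph{factor} is a block of consecutive letters. The \emph{positions} of $w=e_1\cdots e_N$ are $0,\dots,N$, the letter $e_i$ lying between $i-1$ and $i$. Positions $1,\dots,N-1$ are \emph{interior}. The row and column indices of a representation $M$ are its \emph{states}. The \emph{graph of $w$} has a vertex $(i,q)$ for each position $i$ and state $q$, and an edge from $(i-1,p)$ to $(i,q)$ of cost $M(e_i)_{pq}$. Thus $M(w)_{pq}$ is the least cost of a path from $(0,p)$ to $(N,q)$. A path may have no steps. Its \emph{intermediate} vertices are those other than its ends.

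Inequalities between matrices, and expressions such as $cX$, $X-c$ and $\min(X,c)$, are meant entrywise and in ordinary arithmetic. If $X_i'\geq cX_i$ for all $i$, then $X_1'\cdots X_N'\geq c\,(X_1\cdots X_N)$, whatever the value of $N$. We use this without comment.

\section{Rearrangements}\label{sec:re}

The induction alternates between two sorts of representations. One of \emph{kind $\KP_d$} is an arbitrary representation on the states $1,\dots,d$. One of \emph{kind $\KN_d$}, or a \emph{network}, has two more states, a source $\sigma$ and a sink $\tau$. In each of its matrices the entries $(\sigma,\sigma)$ and $(\tau,\tau)$ are $0$, and the other entries of column $\sigma$ and of row $\tau$ are $\infty$. So a path can wait for free in the source before it starts, and in the sink after it ends. In both cases we call $1,\dots,d$ the \emph{inner} states. We order the kinds by
$$\KN_0<\KP_1<\KN_1<\KP_2<\KN_2<\cdots.$$
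For $d\geq 1$, let $m(w)$ be the least entry of $M(w)$ between inner states. Then $m(xy)\geq m(x)+m(y)$. The inner block of a network of kind $\KN_d$ is a representation of kind $\KP_d$.

\begin{defn}
A \emph{system} consists of a word $w$ with pairwise distinct letters, a coloring of its positions, a list of representations, and a list of \emph{meters}. A meter assigns a nonnegative real number to each letter, and is extended to words by addition. The \emph{size} of the system is the total number of colors, representations and meters.

Regard each letter as an arrow from the color on its left to the color on its right. A \emph{rearrangement} of $w$ is a word $u$ in the letters of $w$ whose arrows form a walk with the same first and last color as $w$. Letters may be repeated or omitted. We call $u$ \emph{$\delta$-faithful} if $c(u)\leq c(w)$ for every meter $c$ and $M(u)\geq(1-\delta)M(w)$ for every representation $M$ of the system.
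\end{defn}

\begin{prop}\label{prop:main}
For every kind $\kappa$, every $s$ and every $\eps>0$ there is a computable $B$ such that each system of size at most $s$, with representations of kinds at most $\kappa$, has an $\eps$-faithful rearrangement of complexity at most $B$.
\end{prop}

To \emph{record} some data at a position is to make it a part of the color. The positions of a rearrangement $u$ inherit colors, and with them the recorded data. For instance, once a set of vertices of the graph of $w$ has been recorded, it makes sense to ask whether a vertex of the graph of $u$ belongs to it.

\begin{proof}[Proof of Theorem \ref{thm:normal} from Proposition \ref{prop:main}]
Add a $1\times1$ diagonal block with entry $1$ to each generator, so that the length of a word is an entry. Treat the occurrences of letters in $w$ as distinct. For each finite entry $M(w)_{pq}$ choose a cheapest path, record its state at each position, and let the meter $c_{pq}$ give the cost of each of its steps. In a rearrangement $u$, the recorded states form a path from $p$ to $q$ of cost $c_{pq}(u)$. If $u$ is $\eps$-faithful, then
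$$(1-\eps)M(w)_{pq}\leq M(u)_{pq}\leq c_{pq}(u)\leq c_{pq}(w)=M(w)_{pq}.$$
Infinite entries stay infinite by faithfulness.
\end{proof}

\begin{lem}\label{lem:base}
Proposition \ref{prop:main} holds for $\kappa\leq\KP_1$.
\end{lem}
\begin{proof}
In a network of kind $\KN_0$, the entry $(\sigma,\tau)$ of a word is a minimum over its letters, and no rearrangement decreases it. A representation of kind $\KP_1$ is additive. If its value on $w$ is infinite, mark one letter of infinite value. Let $c_1,\dots,c_r$ be the other representations of kind $\KP_1$ together with the meters; we may assume $r\geq1$. Let $k$ be the number of colors and put $\eta=\eps/(rk)$.

Mark the first letter, and every letter $e$ with $c_i(e)>\eta\, c_i(w)$ for some $i$. There are at most $r/\eta$ letters of the latter sort. Also mark one position of each color. The marks cut $w$ into stretches of unmarked letters. While a stretch has $k$ or more letters, delete from it a factor of length at most $k$ whose two ends have the same color. What remains is a rearrangement $w_0$ that visits every color, and whose length is bounded in terms of $s$ and $\eps$.

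Write $\mathbf c=(c_1,\dots,c_r)$. The vector $\mathbf c(w)-\mathbf c(w_0)$ is the sum of $\mathbf c(Z)$ over the deleted factors $Z$. By Carath\'eodory's theorem it equals $\sum_j t_j\mathbf c(Z_j)$ for at most $r$ deleted factors $Z_j$ and real numbers $t_j\geq0$. Obtain $u$ by inserting each $Z_j^{\lfloor t_j\rfloor}$ into $w_0$ at a position of the right color. Since $c_i(Z_j)\leq k\eta\,c_i(w)$, we have $(1-\eps)c_i(w)\leq c_i(u)\leq c_i(w)$ for all $i$.
\end{proof}

From now until the end of Section \ref{sec:proof}, \emph{bounded} means bounded by a computable function of $d$, of the size of the system, and of the accuracy parameters in play. Bounds never depend on $w$ or on the matrices. Fix a kind $\kappa$, equal to $\KP_d$ or $\KN_d$ with $d\geq1$.

\begin{defn}
A condition on rearrangements of $w$ is \emph{enforceable} if we can refine the coloring, add representations of kinds lower than $\kappa$, and choose $\delta>0$, so that every rearrangement for the refined coloring that is $\delta$-faithful to the added representations satisfies the condition. The number of colors, the number of added representations and $1/\delta$ are required to be bounded.
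\end{defn}

\begin{lem}\label{lem:rules}
\begin{enumerate}[(a)]
\item The conjunction of boundedly many enforceable conditions is enforceable.
\item Let $w=v_1\cdots v_T$ with $T$ bounded, and let an enforceable condition be given for each $v_j$. Then it is enforceable that $u=v_1'\cdots v_T'$, where $v_j'$ is a rearrangement of $v_j$ that satisfies its condition.
\item For $M$ of kind $\kappa$, it is enforceable that $M(u)$ and $M(w)$ have the same infinite entries.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), take the common refinement of the colorings, all added representations, and the smallest $\delta$. For (b), give each end of each $v_j$ a color of its own, and record $j$ at the interior positions of $v_j$. Every rearrangement then factors as stated. Refine the coloring inside $v_j$ as its condition requires, and extend the representations added for $v_j$ by the identity matrix on all other letters. For (c), record at position $i$ which entries of $M(e_1\cdots e_i)$ are finite. By induction along $u$, the set recorded at a position of $u$ is the set of finite entries of the corresponding prefix of $u$.
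\end{proof}

\section{Narrow paths}\label{sec:narrow}

In this section $M$ has kind $\kappa\in\{\KP_d,\KN_d\}$. A set $W$ of vertices of the graph of $w$ is \emph{narrow} if it has at most $d-1$ vertices at each position. For vertex sets $I$ and $F$, an \emph{$(I,W,F)$-path} is a path with at least one step that starts in $I$, ends in $F$, and has all its intermediate vertices in $W$.

\begin{lem}\label{lem:network}
Suppose that $W$ is narrow and that every $(I,W,F)$-path in the graph of $w$ costs at least $\theta\geq0$. Record $I$, $W$ and $F$. For each $\delta>0$, it is enforceable that every $(I,W,F)$-path in the graph of $u$ costs at least $(1-\delta)\theta$.
\end{lem}
\begin{proof}
At each position, number the vertices of $W$ in the order of their states. Define a network $L$ of kind $\KN_{d-1}$ from the edges between positions $i-1$ and $i$ as follows. For inner states $x,y$, let $L(e_i)_{xy}$ be the cost of the edge from the $x$-th to the $y$-th vertex of $W$. Let $L(e_i)_{\sigma y}$ be the least cost of an edge from $I$ to the $y$-th vertex, let $L(e_i)_{x\tau}$ be the least cost of an edge from the $x$-th vertex to $F$, and let $L(e_i)_{\sigma\tau}$ be the least cost of an edge from $I$ to $F$. An entry is $\infty$ if there is no such edge. For every rearrangement $u$, including $w$, the least cost of an $(I,W,F)$-path is $L(u)_{\sigma\tau}$. So it suffices to add $L$.
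\end{proof}

A general path need not stay in a narrow set. The next lemma gives a situation in which a cheap path can switch between two narrow sets only a bounded number of times.

\begin{lem}\label{lem:narrow}
Let $0<\theta<\infty$ and $0<\eps,\rho\leq1$. Let $\gamma$ be a path in the graph of $w$ that consists of one inner vertex $\gamma_i$ at each interior position $i$. Call an inner vertex $z$ at an interior position \emph{far} if every path from $\gamma$ to $z$ costs at least $\rho\theta$, or if every path from $z$ to $\gamma$ costs at least $\rho\theta$. Suppose that there is an interval $J$ of interior positions, possibly empty, such that
\begin{enumerate}[(i)]
\item the part of $\gamma$ over $J$ costs at most $\eps\theta$, and
\item every interior position outside $J$ carries a far vertex.
\end{enumerate}
Then the condition $M(u)\geq\min(M(w),\theta)-2\eps\theta$ is enforceable. The bounds depend on $\eps$ and $\rho$, but not on $\theta$.
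\end{lem}
\begin{proof}
Rescale so that $\theta=1$. By Lemma \ref{lem:rules}(a) it suffices to treat one entry $(p,q)$, and we may assume $p\neq\tau$ and $q\neq\sigma$. Put $T=12/\rho+8$ and $\eta=\eps/(2T+2)$. For a vertex $z$ of the graph of $w$, let $D(z)$ be the minimum of $1$ and the least cost of a path from $(0,p)$ to $z$. Let $\tD(z)$ be $D(z)$ rounded down to a multiple of $\eta$. In the graph of $w$, a path from $z$ to $z'$ costs at least $\tD(z')-\tD(z)-\eta$.

Give the positions $0$ and $N$ colors of their own. At each position record the values of $\tD$. At each interior position $i$ record the state of $\gamma_i$, which vertices are far and for which of the two reasons, and whether $i$ lies before, in or after $J$. For $i\in J$ also record
$$h_i=\min\{\tD(\gamma_j): j\in J,\ j\leq i\}.$$
By (i) we have $h_i\leq\tD(\gamma_i)\leq h_i+\eta+\eps$. In any rearrangement, the positions recorded as lying in $J$ form an interval, and $h$ does not increase along it.

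Let $W_1$ consist of the inner vertices at interior positions that are not on $\gamma$. Let $W_2$ consist of the inner vertices at interior positions outside $J$ that are not far. Both sets are narrow, the second by (ii). Call a path with at least one step \emph{narrow} if its intermediate vertices all lie in $W_1$, or all lie in $W_2$. Apply Lemma \ref{lem:network} with $\delta=\eta$ to $W_1$ and $W_2$ and each pair of level sets of $\tD$. Apply it also to $W_1$ and the paths from $\gamma$ to the far vertices of the first sort, and from the far vertices of the second sort to $\gamma$. This enforces the following in the graph of $u$.
\begin{enumerate}[(a)]
\item A narrow path from $z$ to $z'$ costs at least $\tD(z')-\tD(z)-2\eta$.
\item A path of inner vertices that visits $\gamma$, then a far vertex, and then $\gamma$ again, costs at least $\rho/2$.
\end{enumerate}
For (b), use the subpath from the last visit to $\gamma$ before the far vertex, or the subpath to the first visit after it.

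Let $\pi$ be a path through the graph of $u$ from $p$ to $q$ of cost less than $1$. Remove its initial steps within $\sigma$ and its final steps within $\tau$, if there are any. All its intermediate vertices are now inner. At its first vertex $\tD=0$. At its last vertex $\tD\geq\min(M(w)_{pq},1)-\eta$, because waiting in $\tau$ is free.

Cut $\pi$ at its first and last vertex over $J$, and at the first and last of its vertices over $J$ that lie on $\gamma$, where these exist. We obtain at most five parts. The middle part runs from a vertex $z$ of $\gamma$ to a later vertex $z'$ of $\gamma$, both over $J$. Since $h$ does not increase,
\begin{equation}\label{eqn:skip}
\tD(z')-\tD(z)\leq \eta+\eps.
\end{equation}
The second and fourth parts have their intermediate vertices in $W_1$, so they are narrow.

The first and fifth parts have no intermediate vertex over $J$. Split each of them greedily, from the left, into longest narrow segments. A segment other than the last cannot be extended, so it contains both a vertex of $\gamma$ and a far vertex. By (b), three consecutive such segments cost at least $\rho/2$. As $\pi$ costs less than $1$, each of the two parts has at most $6/\rho+3$ segments.

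Thus $\pi$ consists of at most $T$ narrow paths and at most one part satisfying (\ref{eqn:skip}). The increments of $\tD$ telescope, and (a) shows that $\pi$ costs at least
$$\min(M(w)_{pq},1)-\eta-2\eta T-(\eta+\eps)=\min(M(w)_{pq},1)-2\eps.$$
Paths of cost at least $1$ satisfy this bound as well.
\end{proof}

For $M$ of kind $\KP_d$, call a word $y$ \emph{balanced} if every entry of $M(y)$ is at most $(1+\eps)\,m(y)$. Balanced factors are the only obstruction to the hypothesis of Lemma \ref{lem:narrow}.

\begin{lem}\label{lem:prime}
Let $M$ have kind $\KP_d$ and let $0<\eps<1/2$. If no proper factor of $w$ is balanced, then the condition $M(u)\geq(1-2\eps)M(w)$ is enforceable.
\end{lem}
\begin{proof}
Zero entries need nothing, and infinite entries are covered by Lemma \ref{lem:rules}(c). Let $\theta$ be a positive finite entry of $M(w)$. It suffices to verify the hypothesis of Lemma \ref{lem:narrow} with $\rho=\eps^2/6$. Let $\gamma$ be the interior part of a path through the graph of $w$ of cost $m(w)$. Each subpath of $\gamma$ is a cheapest path between its ends. Write $\Gamma(i,j)$ for the cost of $\gamma$ from position $i$ to position $j$, and put $r=\rho\theta$.

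Call an interior position \emph{tight} if it carries no far vertex. We claim that $\Gamma(i,j)\leq\eps\theta$ for all tight positions $i<j$. The smallest interval $J$ containing the tight positions then satisfies (i) and (ii).

Suppose instead that $\Delta=\Gamma(i,j)>\eps\theta$. Let $z$ be a vertex at position $i$ and $z'$ a vertex at position $j$. By tightness there are paths
$$\gamma_{i^-}\to z\to\gamma_{i^+},\qquad \gamma_{j^-}\to z'\to\gamma_{j^+},$$
each of the four costing less than $r$. A path from $z$ to $z'$ extends to a path from $\gamma_{i^-}$ to $\gamma_{j^+}$, so it costs at least $\Delta-2r$. Next, $\Gamma(i,i^+)\leq\Gamma(i^-,i^+)<2r$, and likewise $\Gamma(j^-,j)<2r$. Since $\Delta>4r$, we get $i^+<j^-$. Hence there is a path $z\to\gamma_{i^+}\to\gamma_{j^-}\to z'$ of cost at most $\Delta+2r$. Finally $\Delta+2r\leq(1+\eps)(\Delta-2r)$, because $(4+2\eps)r\leq\eps^2\theta<\eps\Delta$. So the proper factor between $i$ and $j$ is balanced, a contradiction.
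\end{proof}

\section{The normal form}\label{sec:proof}

We prove Proposition \ref{prop:main} by induction on $\kappa$ and, for fixed $\kappa>\KP_1$, on the number $r$ of representations of kind $\kappa$. The size and the accuracy are arbitrary at every stage. Lemma \ref{lem:base} starts the induction, and the case $r=0$ is the proposition for the previous kind.

So assume the proposition for systems with at most $r$ representations of kind $\kappa$ and all others of lower kinds. Fix such a system on $w$, the \emph{background}, and one more representation $M$ of kind $\kappa$. Enforcing a condition adds nothing of kind $\kappa$. Therefore each enforceable condition holds for some rearrangement of bounded complexity that is as faithful to the background as we wish. It suffices to achieve in addition
\begin{equation}\label{eqn:goal}
M(u)\geq(1-9\eps)M(w)
\end{equation}
for a given $\eps\leq1/10$.

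We shall use the induction hypothesis on two levels. If $w=v_1\cdots v_n$, let $V$ be the word of length $n$ in which each $v_j$ counts as one letter. Its positions are the cut positions of $w$, and it inherits the colors, meters and representations of the background.

\begin{lem}\label{lem:group}
Let $w=v_1\cdots v_n$, where $n$ need not be bounded. Let an enforceable condition be given for $V$, and one for each $v_j$, with bounds independent of $j$. For each $\delta>0$ there are rearrangements $U$ of $V$ and $v_j'$ of $v_j$ satisfying these conditions, such that substituting $v'_j$ for $v_j$ in $U$ gives a rearrangement $u$ of $w$ that has bounded complexity and is $\delta$-faithful to the background.
\end{lem}
\begin{proof}
Choose $U$ and the $v_j'$ of bounded complexity and $(\delta/2)$-faithful to the background. Since $v_j'$ has the same end colors as $v_j$, the word $u$ is a rearrangement of $w$. Its complexity is at most that of $U$ times the largest complexity of a $v_j'$. For meters $c$ and representations $L$ of the background, $c(u)\leq c(U)\leq c(w)$ and $L(u)\geq(1-\delta/2)L(U)\geq(1-\delta)L(w)$.
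\end{proof}

\subsection{The step for $\KP_d$, $d\geq2$}
If $m(w)=\infty$, Lemma \ref{lem:rules}(c) suffices. Otherwise, cut off the shortest prefix of $w$ that contains a balanced factor, write it as $xy$ with $y$ its shortest balanced suffix, and repeat on the rest. This gives
$$w=x_0\,y_1x_1y_2\cdots x_{k-1}y_k\,x_k.$$
The $x_j$ may be empty and have no balanced factor. The $y_j$ are balanced and have no balanced proper factor. Lemma \ref{lem:prime} applies to each nonempty one of these words.

We may treat $x_0$, $z=y_1x_1\cdots y_k$ and $x_k$ separately and concatenate the results. Lemma \ref{lem:prime} deals with $x_0$ and $x_k$. If $k\geq1$, let $v_1,\dots,v_n$ be the nonempty factors displayed in $z$. Take a cheapest path through each $x_j$ in $z$, and join these paths across the $y_j$. This can be done with any prescribed first and last state, so
\begin{equation}\label{eqn:upper}
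M(z)_{pq}\leq(1+\eps)\sum_{j=1}^n m(v_j)\quad\mbox{ for all }p,q.
\end{equation}

Apply Lemma \ref{lem:group} to $z$. On $v_j$ enforce $M(v_j')\geq(1-2\eps)M(v_j)$. On $V$ add the representation $v_j\mapsto m(v_j)$, which has kind $\KP_1<\KP_d$. It enforces that the sum of $m$ over the letters of $U$ is at least $(1-\eps)\sum_jm(v_j)$. By superadditivity of $m$, every entry of $M(u)$ is at least $(1-2\eps)(1-\eps)\sum_jm(v_j)$. With (\ref{eqn:upper}) this gives $M(u)\geq(1-4\eps)M(z)$, and (\ref{eqn:goal}) follows.

\subsection{The step for $\KN_d$, $d\geq1$}
Infinite entries are covered by Lemma \ref{lem:rules}(c). For entries between inner states, (\ref{eqn:goal}) is enforced by adding the inner block of $M$, which has kind $\KP_d<\KN_d$. There remain the positive finite entries $(p,\tau)$, $(\sigma,q)$ and $(\sigma,\tau)$, with $p,q$ inner.

Given $0<\theta<\infty$, cut $w$ into \emph{$\theta$-pieces} as follows. Repeatedly remove the shortest prefix $v$ with $m(v)>\eps\theta$, and let whatever is left be the last piece. A piece without its last letter has $m\leq\eps\theta$. So Lemma \ref{lem:narrow} applies to each piece $v$, with $J$ the set of all its interior positions. Adding also the inner block, we can enforce that a rearrangement $v'$ of $v$ satisfies
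\begin{equation}\label{eqn:copy}
M(v')\geq\min(M(v),\theta)-2\eps\theta,\qquad M(v')_{xy}\geq(1-\eps)M(v)_{xy}\ \mbox{ for inner }x,y.
\end{equation}

\textbf{Case 1: the entries $(p,\tau)$ and $(\sigma,q)$.} We show that (\ref{eqn:goal}) is enforceable for these entries. By left-right symmetry, consider $\theta=M(w)_{p\tau}$. Let $v_1,\dots,v_T$ be the first $\lceil1/\eps\rceil$ of the $\theta$-pieces, or all of them if there are fewer. By Lemma \ref{lem:rules}(b), we can enforce that $u$ consists of rearrangements $v_1',\dots,v_T'$ satisfying (\ref{eqn:copy}), followed by a rearrangement of the rest of $w$, if any.

Take a path of finite cost from $p$ to $\tau$ in the graph of $u$. If it is still in an inner state after $v_T'$, then $T=\lceil 1/\eps\rceil$, none of these pieces is the last, and the path costs at least $T(1-\eps)\eps\theta\geq(1-\eps)\theta$. Otherwise it enters $\tau$ within some $v_j'$. Let $p=x_0,\dots,x_{j-1}$ be its states at the preceding cuts, and put
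$$a=\sum_{i<j}M(v_i)_{x_{i-1}x_i},\qquad b=M(v_j)_{x_{j-1}\tau}.$$
Then $a+b\geq M(w)_{p\tau}=\theta$. By (\ref{eqn:copy}) the path costs at least
$$(1-\eps)a+\min(b,\theta)-2\eps\theta\geq(1-3\eps)\theta.$$

\textbf{Case 2: the entry $(\sigma,\tau)$.} Add to the background everything needed to enforce the conditions above, and let $\delta$ be small enough for them. The background still has at most $r$ representations of kind $\KN_d$.

Let $\theta=M(w)_{\sigma\tau}$ and $\eta=\eps^2\theta$. Let $D(z)$ be the minimum of $\theta$ and the least cost of a path from $(0,\sigma)$ to $z$, and let $\tD$ be $D$ rounded down to a multiple of $\eta$. At every position, $D=0$ at $\sigma$ and $D=\theta$ at $\tau$. Apply Lemma \ref{lem:group} to the factorization of $w$ into all its $\theta$-pieces. On each piece enforce (\ref{eqn:copy}). On $V$ record the values of $\tD$, and give the last position a color of its own.

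Take a path from $\sigma$ to $\tau$ in the graph of $u$ of cost less than $\theta$. If it leaves $\sigma$ and enters $\tau$ within the same factor $v'$, then it costs at least $(1-2\eps)\theta$, by (\ref{eqn:copy}) and $M(v)_{\sigma\tau}\geq\theta$. Otherwise, between these two events it crosses $l\geq0$ whole factors in inner states. None of them comes from the last piece of $w$, which occurs only at the end of $U$. So each costs at least $(1-\eps)\eps\theta$, and $l\leq2/\eps$.

Consider the $l+2$ factors from the one in which the path leaves $\sigma$ to the one in which it enters $\tau$. If it crosses such a factor $v'$ from state $x$ to state $y$, then $\min(M(v)_{xy},\theta)$ is at least the increment of $\tD$ minus $\eta$. Let $S$ be the sum of these $l+2$ minima. The increments telescope, so
$$S\geq\theta-(l+3)\eta\geq(1-4\eps)\theta.$$
Use the first inequality of (\ref{eqn:copy}) on the two outer factors and the second on the others. The path costs at least $(1-\eps)S-4\eps\theta\geq(1-9\eps)\theta$. This proves (\ref{eqn:goal}).

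In both steps, the induction hypothesis was used with sizes and accuracies that are computable from the given ones. This completes the proofs of Proposition \ref{prop:main} and Theorem \ref{thm:normal}. \qed

\section{Cones and growth rates}\label{sec:cones}

We first describe the matrices of words of bounded complexity exactly. The next lemma is a standard cycle removal argument; compare \cite{HA}. For a walk $P$ in the complete digraph with loops on the states of a matrix $X$, write $|P|$ for its number of steps and $X(P)$ for its cost.

\begin{lem}\label{lem:power}
Let $X$ be a $d\times d$ matrix and let $k>2d^2$. Then
$$(X^k)_{pq}=\min_{(P,Z)}\Big(X(P)+\frac{k-|P|}{|Z|}\,X(Z)\Big),$$
where $P$ ranges over the walks from $p$ to $q$ with $|P|\leq2d^2$, and $Z$ over the simple cycles that meet $P$ and whose length divides $k-|P|$.
\end{lem}
\begin{proof}
Each pair $(P,Z)$ gives a walk with $k$ steps. Conversely, take a cheapest such walk, and suppose that its cost is finite. Mark one visit to each of its states. Delete simple cycles between the marks until each of the at most $d+1$ stretches has fewer than $d$ steps. Let $Z$ be a deleted cycle of least mean cost. Among any $|Z|$ deleted cycles, some nonempty subfamily has total length divisible by $|Z|$. It can be traded for copies of $Z$ at no extra cost. Repeat this until fewer than $|Z|$ of the deleted cycles are left, and reinsert those to obtain $P$.
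\end{proof}

Call a polynomial \emph{admissible} if its coefficients are nonnegative and it has degree at most one in each variable.

\begin{lem}\label{lem:family}
Let $\Sigma$ be finite. The words of complexity at most $B$ form a computable finite union of families $\{E(t):t\in\Z_{\geq1}^{l}\}$, $l\geq 0$, with the following properties. The length $|E(t)|$ is an admissible polynomial in which every variable occurs. Each entry of $M(E(t))$ is identically $\infty$, or is a minimum of finitely many admissible polynomials.
\end{lem}
\begin{proof}
A power of a power is a power, so there are finitely many shapes of expressions with at most $B$ letters. An exponent is either a constant at most $2d^2+d!$, or has the form $k_0+d!\,t_i$ with $2d^2<k_0\leq2d^2+d!$ and a new variable $t_i\geq1$. This gives finitely many families. The claims follow by induction on the expression. Indeed, sums and minima of minima of admissible polynomials are again of this form. In Lemma \ref{lem:power} the set of pairs $(P,Z)$ does not depend on $t_i$, and $t_i$ multiplies only polynomials in other variables.
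\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
Replacing each positive finite entry of the generators by $1$ changes all entries of all products by a bounded factor, so we may do this. By Theorem \ref{thm:normal} with $\eps=1/2$, it suffices to consider the words of complexity at most $B(d,1/2)$, and hence a single family of Lemma \ref{lem:family}. The pattern is constant on a family.

For $t_i\geq1$, a nonzero admissible polynomial is within a constant factor of its largest monomial. Put $x_i=\log t_i$. Up to a bounded error, each coordinate of our point is then a minimum of maxima of linear forms in $x$ with coefficients in $\{0,1\}$. These functions define a piecewise linear map $\Phi$ on the orthant $\R_{\geq0}^l$, with finitely many rational cones of linearity. The image of $\Phi$ is a finite union of rational polyhedral cones. It is at finite Hausdorff distance from the points of the family, because $\Phi$ is Lipschitz and each $x_i\geq0$ is within $\log2$ of the logarithm of an integer.
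\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}, except for its last sentence]
Fix $0<\eps<1$, and take the families of Lemma \ref{lem:family} for $B(d,\eps)$. Discard those on which $f=\infty$. On each of the others, $F_E(t)=f(E(t))$ and $\Lambda_E(t)=|E(t)|$ extend to real $t$ by their formulas. Choose an integer $T\geq 1$ with $T\geq l/\eps$ for all families, and put $\Omega=\{1,\dots,T\}\cup[T,\infty)$. For large real $x$ define
$$g(x)=\max\{F_E(t): E\mbox{ a family},\ t\in\Omega^l,\ \Lambda_E(t)\leq x\}.$$
The maximum is over compact sets. Rounding $t\in\Omega^l$ down to an integer point does not increase $\Lambda_E$, and multiplies $F_E$ by at least $(1-1/T)^l\geq1-\eps$. Together with Theorem \ref{thm:normal}, this gives
$$(1-\eps)\,g(n)\leq G_f(n)\leq(1-\eps)^{-1}g(n).$$

The function $g$ is semialgebraic by the Tarski--Seidenberg theorem, and it is eventually positive. Such a function satisfies $g(x)=(c_\eps+o(1))x^{\alpha}$ with $c_\eps>0$ and $\alpha$ rational \cite[Appendix A.2]{Hor}. By the last display, $\alpha$ does not depend on $\eps$, and all limit points of $G_f(n)/n^\alpha$ lie between $(1-\eps)c_\eps$ and $(1-\eps)^{-1}c_\eps$. As $\eps$ is arbitrary, there is a limit $c>0$. We have $0\leq\alpha\leq1$, since $G_f$ is nondecreasing and at most linear.

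For rational data, Tarski's decision procedure tests whether $g(x)/x^\beta$ has a positive finite limit for a given rational $\beta$. Running through all $\beta$ finds $\alpha$. The same procedure approximates $c_\eps$, and hence $c$.
\end{proof}

The argument also compares any number of distance functions at different scales.

\begin{cor}\label{cor:compare}
Let $f_1,\dots,f_r$ be distance functions with rational data, and let $a_1,\dots,a_r$ be rational numbers. Consider the supremum of $f_1(w)^{a_1}\cdots f_r(w)^{a_r}$ over the words on which all $f_i$ are positive and finite. One can decide whether it is finite, and if so approximate it to any relative precision.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:normal} to the direct sum of the representations. Keep the families on which all $f_i$ are positive and finite, and let $t$ range over $\Omega^l$ as above. This changes the supremum by a factor between $(1-\eps)^{A}$ and $(1-\eps)^{-A}$, where $A=2\sum_i|a_i|$. The new supremum is that of a semialgebraic function on a semialgebraic set.
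\end{proof}

We now return to the max-plus setting of \cite{Tran}, with entries of any sign.

\begin{cor}\label{cor:maxplus}
Let $A(a)$, $a\in\Sigma$, be finitely many square matrices over $(\R\cup\{-\infty\},\max,+)$. Suppose that their entrywise maximum $S$ has a finite largest cycle mean $\lambda$. Fix $i,j$ such that $A(w)_{ij}$ is finite for some $w$. Then
$$\max\{\lambda|w|-A(w)_{ij}: |w|\leq n,\ A(w)_{ij}>-\infty\}$$
is either bounded, or equal to $(c+o(1))n^\alpha$ with $c>0$ and $\alpha\in(0,1]$ rational.
\end{cor}
\begin{proof}
The polytrope $\{x: S_{pq}+x_q-x_p\leq\lambda\mbox{ for all }p,q\}$ is nonempty, since $S-\lambda$ has no positive cycle. Choose $x$ in it, and put $M(a)_{pq}=\lambda+x_p-x_q-A(a)_{pq}\in[0,\infty]$. Then $M(w)_{ij}=\lambda|w|+x_i-x_j-A(w)_{ij}$. Apply Theorem \ref{thm:growth}.
\end{proof}

\section{Examples}\label{sec:ex}

We write $\asymp$ for equality up to constant factors. In this section blocks may be empty.

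\begin{ex}[The error in Theorem \ref{thm:normal} is necessary]
Let
$$f(a^{n_0}b\,a^{n_1}b\cdots b\,a^{n_s})=\min\big(s,\ \min_j(j+n_j)\big).$$
This is a distance function: a path pays for each $b$, either to the end or until it picks a block and pays for the letters of that block. For an integer $y\geq1$, the unique shortest word with $f\geq y$ is the staircase $a^yb\,a^{y-1}b\cdots ab$. Hence $G_f(n)=(\sqrt2+o(1))\sqrt n$. If Theorem \ref{thm:normal} held with $\eps=0$, the staircases would have bounded complexity. They do not, since they contain $y-1$ different factors $ba^ib$, and one concatenation or power creates at most one new factor of this form.
\end{ex}

\begin{ex}[The exponent $2/3$]\label{ex:23}
Let $g(a^{n_0}b\cdots b\,a^{n_s})=\min(s,n_0,\dots,n_s)$, so that $g(v)\leq\sqrt{|v|}$. With a new letter $\#$, put
$$f(v_0\#\cdots\#v_s)=\min\Big(\sum_jg(v_j),\ \min_j|v_j|\Big).$$
If $f(w)=y>0$, then all $|v_j|\geq y$, and $y\leq\sum_j\sqrt{|v_j|}\leq|w|/\sqrt y$. Thus $f(w)\leq|w|^{2/3}$. The word made of $k$ blocks $(a^kb)^ka^k$ has $f=k^2$ and length $k^3+O(k^2)$. So $G_f(n)=(1+o(1))\,n^{2/3}$.
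\end{ex}

\begin{ex}[All rational exponents]
We iterate the two constructions of Example \ref{ex:23}. Let $f$ be a distance function that is finite on all words and zero on the empty word, with $G_f(n)\asymp n^\alpha$ and $0<\alpha\leq1$. With a new letter $\#$ and $w=v_0\#\cdots\#v_s$, define
$$f_1(w)=\min\big(s,\ \min_jf(v_j)\big),\qquad f_2(w)=\min\Big(\sum_jf(v_j),\ \min_j|v_j|\Big).$$
Both are distance functions. A minimum of two is given by a direct sum. A minimum over blocks is computed by waiting for free before and after one chosen block. The sum is computed by letting $\#$ lead from the final to the initial states at no cost. Entries in $\{0,1,\infty\}$ suffice if they do for $f$.

For large $n$ choose $v$ with $|v|\leq n$ and $f(v)\asymp n^\alpha$. Then $|v|\asymp n$. The word with $\lceil n^\alpha\rceil+1$ blocks $v$ has length $\asymp n^{1+\alpha}$ and $f_1\asymp n^\alpha$. The word with $\lceil n^{1-\alpha}\rceil$ blocks $v$ has length $\asymp n^{2-\alpha}$ and $f_2\asymp n$.

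For the converse, fix $C$ with $f(v)\leq C|v|^\alpha$ for all $v$. If $f_1(w)=y>0$, then $w$ has more than $y$ blocks, each of length at least $(y/C)^{1/\alpha}$. If $f_2(w)=y>0$, then all $|v_j|\geq y$, so $y\leq C\sum_j|v_j|^\alpha\leq Cy^{\alpha-1}|w|$. Therefore
$$G_{f_1}(n)\asymp n^{\alpha/(1+\alpha)},\qquad G_{f_2}(n)\asymp n^{1/(2-\alpha)}.$$

In the coordinate $x=1/\alpha-1$, the two operations are $x\mapsto x+1$ and $x\mapsto x/(x+1)$. The function $f(w)=|w|$ has $x=0$, and the first operation alone gives Simon's exponents $1/k$. By the Euclidean algorithm, the two together reach every positive rational $x$; they generate the tree of Calkin and Wilf \cite{CW}. So every rational $\alpha\in(0,1]$ occurs. The function equal to $1$ on all nonempty words gives $\alpha=0$. This completes the proof of Theorem \ref{thm:growth}.
\end{ex}

\end{document}
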